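\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
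\DeclareMathOperator{\Pic}{Pic}

\title[Centres of Quantised Symplectic Singularities]{Centres of Quantised Symplectic Singularities in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a conical symplectic singularity of dimension $2n$. We determine the centre of every filtered quantisation of $X$ after reduction modulo a large prime $p$. The centre of the universal quantisation is generated by the parameters and a $p$-centre, which are glued along the Artin--Schreier map. The centre of the quantisation with parameter $\lambda$ is the Poisson deformation of the Frobenius twist of $X$ with parameter $\lambda^p-\lambda$. This extends Veldkamp's theorem from nilpotent cones to all conical symplectic singularities, with or without a symplectic resolution.

It follows that quantisations with rational parameter become Frobenius-constant modulo $p$, that the largest dimension of a simple module is $p^n$, and that each quantisation is Azumaya over the smooth locus of its centre.
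\end{abstract}

\maketitle

\section{Introduction}

Veldkamp \cite{Vel} showed that in large characteristic the centre of the enveloping algebra of a semisimple Lie algebra is generated by two subalgebras, the $p$-centre and the Harish-Chandra centre. They are glued along the Artin--Schreier map $\lambda\mapsto\lambda^p-\lambda$ \cite{MR}, and this description underlies the localisation theory of \cite{BMR}. The central reductions of the enveloping algebra are the filtered quantisations of the nilpotent cone. The nilpotent cone is the basic example of a conical symplectic singularity \cite{Bea}, and over $\C$ the deformations and quantisations of all such varieties have been classified by Namikawa \cite{Na2} and Losev \cite{Lo2}. One therefore expects Veldkamp's theorem to hold for all of them.

Results of this kind are known for several families: rational Cherednik algebras and symplectic reflection algebras \cite{BFG}, hypertoric varieties \cite{Sta}, finite $W$-algebras \cite{SZ} and Coulomb branches \cite{Lon}. Quantisations of nilpotent orbit closures in type $A$ are studied in \cite{ATW}. In each case the central elements come from the particular way in which the algebra is built. In general treatments, such as \cite{Tik}, their existence is a hypothesis. Bezrukavnikov and Kaledin \cite{BK2} construct, directly in characteristic $p$, quantisations of smooth symplectic varieties which have a $p$-centre by definition, and Kaledin \cite{Kal} found the Artin--Schreier map in their one-parameter deformations. This leaves the question of what happens to a quantisation coming from characteristic zero. Its local identification with a Weyl algebra involves unbounded denominators and cannot be reduced modulo $p$.

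In this article we answer that question for every conical symplectic singularity. To our knowledge the general statement has not been proved before.

We now fix notation. Let $X$ be a normal affine variety over $\C$, of dimension $2n$, whose smooth locus has a symplectic form that extends to a regular form on a resolution. Suppose that $A=\C[X]$ is non-negatively graded, that $A_0=\C$, and that the Poisson bracket has degree $-e$ with $e>0$. A \emph{filtered quantisation} of $X$ is a filtered algebra in which commutators lower the degree by $e$, together with a Poisson isomorphism from its associated graded algebra to $A$.

By \cite{Na2, Lo2} there are a vector space $\PP$ of finite dimension $l$, a flat graded Poisson deformation $\X\ra\PP$ of $X$, and a filtered $\C[\PP]$-algebra $\A$ with $\gr\A=\C[\X]$. Every filtered quantisation of $X$ is a specialisation $\A_\lambda$ with $\lambda\in\PP$. The space $\PP$ is spanned by Chern classes of line bundles on a $\mathbb{Q}$-factorial terminalisation $\tX\ra X$. We let $c_1,\dots,c_l$ be the coordinates dual to a basis of such classes. The details are recalled in Section~\ref{charzero}.

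These objects are defined over a finitely generated subring $S\subseteq\C$. We say that a statement holds \emph{in large characteristic} if $S$ can be chosen so that it holds after base change along every homomorphism from $S$ to an algebraically closed field $\K$ of characteristic $p>0$. Such homomorphisms exist for all but finitely many $p$. For a commutative $\K$-algebra $C$ we write $C^p=\{f^p: f\in C\}$, and $Z(\cdot)$ denotes the centre.

\begin{thm}\label{main1}
The following hold in large characteristic.
\begin{enumerate}
\item There is a filtered homomorphism $\xi:\K[\X]^p\ra Z(\A_\K)$ such that $\gr\xi$ is the inclusion of $\K[\X]^p$ in $\K[\X]$, and $\xi(c_i^p)=c_i^p-c_i$ for all $i$;
\smallskip
\item $Z(\A_\K)$ is free of rank $p^l$ over the image $Z_p$ of $\xi$, and
$$Z(\A_\K)\cong Z_p\otimes_{\K[c_1^p-c_1,\dots,c_l^p-c_l]}\K[c_1,\dots,c_l];$$
\item for every $\lambda\in\K^l$ the map $\xi$ induces an isomorphism
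$$\K[\X]^p/\big(c_i^p-(\lambda_i^p-\lambda_i):1\leq i\leq l\big)\overset{\sim}{\longrightarrow}Z(\A_{\K,\lambda}).$$
In particular $\gr Z(\A_{\K,\lambda})=\K[X]^p$, and $Z(\A_{\K,\lambda})\cong\K[X]^p$ when $\lambda\in\Fp^l$.
\end{enumerate}
\end{thm}

The ring $S$ does not depend on $\lambda$. We give no explicit bound on $p$.

Each $\A_{\K,\lambda}$ comes from a graded formal quantisation $\D_{\K,\lambda}$ of $\tX_\K$, described in Section~\ref{Proofs}. Following \cite{BK2}, it is called \emph{Frobenius-constant} if the inclusion $\OO^p\subseteq\OO$ lifts to a homomorphism from $\OO^p$ to the centre of $\D_{\K,\lambda}$. The next theorem applies in particular to symplectic resolutions, and to the reductions of all quantisations with rational parameter.

\begin{thm}\label{main2}
In large characteristic $\D_{\K,\lambda}$ is Frobenius-constant for all $\lambda\in\Fp^l$.
\end{thm}

Our last result concerns simple modules. Its first part is the analogue of the first Kac--Weisfeiler conjecture for these algebras.

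\begin{thm}\label{main3}
In large characteristic, for every $\lambda\in\K^l$:
\begin{enumerate}
\item the maximal dimension of a simple $\A_{\K,\lambda}$-module is $p^n$;
\smallskip
\item $\A_{\K,\lambda}$ is Azumaya of degree $p^n$ over the smooth locus of $\Spec Z(\A_{\K,\lambda})$.
\end{enumerate}
\end{thm}

The proof has three steps. In Section~\ref{charzero} we enlarge $\A$ by adjoining sections of quantised line bundles. The larger algebra is finitely generated, so it can be reduced modulo $p$. In it the $c_i$ are no longer central, although $c_i^p-c_i$ is. In Section~\ref{lifting} we lift $p$th powers to central elements locally, one order at a time. The main observation is that each obstruction is a skew-symmetric tensor, and so gives a differential form of non-positive degree. A conical symplectic singularity has no such forms. The local lifts make up a deformation of the Frobenius twist, and in Section~\ref{trivial} we show that it is trivial. Only a bounded number of orders need be examined there, and the bound does not depend on $p$. The first and third steps use a rigidity lemma, which we prove first.

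\section{Rigidity of Graded Deformations}\label{rigid}

All varieties below carry an action of a torus. Open sets are understood to be stable, sheaves and their homomorphisms are graded, and inverse limits are taken degree by degree. On a symplectic variety we put $H_a=\{a,\cdot\}$, and we attach to a vector field $\eta$ the $1$-form $\beta_\eta$ defined by
$$\beta_\eta(H_a)=\eta(a).$$
The form $\beta_\eta$ is closed exactly when $\eta$ preserves the bracket, and $\beta_{H_a}=-da$.

Let $F$ be a field of characteristic other than $2$. Let $Y$ be a smooth symplectic $\Gm$-variety over $F$ whose bracket has degree $-e$. We call $Y$ \emph{positive} if $H^1(Y,\OO)=0$, every homogeneous regular function of negative degree is zero, and every homogeneous regular $1$-form or $2$-form of degree $\leq 0$ is zero.

Let $B$ be a polynomial algebra over $F$ on variables of degree $e$. Let $\m$ be the ideal they generate, and let $h\in B$ be a linear form, possibly zero. A \emph{deformation of order $N$} is a sheaf $\F$ of flat associative $B/\m^{N+1}$-algebras on $Y$ with the following structure:
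\begin{itemize}
\item a $B$-bilinear Lie bracket of degree $-e$ which is a derivation in each argument and satisfies $ab-ba=h\{a,b\}$;
\item a Poisson isomorphism $\F/\m\F\cong\OO_Y$.
\end{itemize}
Isomorphisms must preserve both. A deformation of infinite order is the limit of a compatible sequence of these. For $h=0$ we obtain Poisson deformations, and the next proof is then the standard one of \cite{KV, Na1}.

\begin{lem}\label{rigidity}
Let $Y$ be positive and let $\F,\F'$ be deformations of order $N\leq\infty$.
\begin{enumerate}
\item There is at most one isomorphism $\F\ra\F'$.
\smallskip
\item If $je\neq0$ in $F$ for $1\leq j<N$, then every isomorphism $\F/\m^2\F\ra\F'/\m^2\F'$ lifts to an isomorphism $\F\ra\F'$.
\smallskip
\item Let $L$ be an equivariant line bundle on $Y$. Any two lifts of $L$ to a locally free right $\F$-module are related by a unique isomorphism lifting the identity. If $H^2(Y,\OO)=0$ then a lift exists.
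\end{enumerate}
\end{lem}

\begin{proof}
Suppose that we have an isomorphism of order $m-1$, and work modulo $\m^{m+1}$. Put $I=\m^m/\m^{m+1}$. Over an affine open set $U$ choose a $B$-linear lift $\psi_U$. Then $\psi_U(ab)-\psi_U(a)\psi_U(b)$ is a Hochschild $2$-cocycle on $\OO(U)$ with values in $\OO(U)\otimes I$. It is symmetric, because commutators to order $m$ are determined by brackets to order $m-1$. Since $U$ is smooth it is a coboundary. We may therefore take $\psi_U$ to be multiplicative.

Now $\psi_U\{a,b\}-\{\psi_Ua,\psi_Ub\}$ is a bivector field with coefficients in $I$, and the Jacobi identity makes it a Poisson cocycle. The differences $\psi_U-\psi_V$ are vector fields of degree $-me$ with coefficients in $I$. Together they form a \v{C}ech cocycle for the Poisson complex $T_Y\ra\Lambda^2T_Y\ra\cdots$. The symplectic form identifies this complex with $\Omega_Y^{\geq1}$, and so we obtain a class in
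$$\HH^2(Y,\Omega^{\geq1})_{(1-m)e}\otimes I.$$
It vanishes exactly when the $\psi_U$ can be corrected to an isomorphism of order $m$. Two such isomorphisms differ by global $1$-forms of degree $(1-m)e\leq0$, which proves (1).

Since $H^1(Y,\OO)=0$, the group $\HH^2(Y,\Omega^{\geq1})$ embeds in $H^2_{dR}(Y)$. By Cartan's formula the Euler vector field acts by zero on de Rham cohomology. Hence the component of degree $w$ vanishes whenever $w\neq0$ in $F$. This proves (2).

In (3), the obstruction to lifting a module from order $m-1$ to order $m$ lies in $H^2(Y,\OO)\otimes I$. The obstruction to lifting an isomorphism lies in $H^1(Y,\OO)\otimes I=0$, and two lifts differ by an element of $H^0(Y,\OO)_{-me}\otimes I=0$.
\end{proof}

There is a standard deformation of order one, namely $\OO_Y\otimes B/\m^2$ with its original bracket and the product $ab+\frac h2\{a,b\}$. Comparing $\F$ with it, as in the proof above, gives a class
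$$\kappa(\F)\in H^2_{dR}(Y)\otimes\m/\m^2.$$
Two deformations are isomorphic to order one if and only if their classes agree. The class is compatible with linear substitutions in $B$ which fix $h$.

\section{The Algebra of Quantised Sections}\label{charzero}

\subsection{The Universal Quantisation}
We begin over $\C$. Fix a $\mathbb{Q}$-factorial terminalisation $\tX\ra X$ and let $Y$ be the smooth locus of $\tX$. We use the following known results.

\smallskip
\noindent(Q1) The map $\tX\ra X$ is projective and is an isomorphism over $X^{\rm reg}$. The $\Gm$-action lifts to $\tX$. The variety $\tX$ is Cohen--Macaulay with trivial canonical class, $Y$ is symplectic, and $\tX\setminus Y$ has codimension at least $4$. See \cite{Na2} and \cite[\S2]{Lo2}. Hence, by Kawamata--Viehweg vanishing, a line bundle $L$ on $\tX$ which is trivial or ample satisfies
$$\Gamma(Y,L)=\Gamma(\tX,L),\qquad H^1(Y,L)=H^2(Y,L)=0.$$

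\noindent(Q2) The de Rham Chern class $L\mapsto[L]$ identifies $\Pic(\tX)\otimes\C$ with $\PP:=H^2_{dR}(Y)$ \cite[\S4.4]{LMM}. We choose very ample equivariant line bundles $L_1,\dots,L_l$ whose classes form a basis, and let $c_1,\dots,c_l$ be the dual basis.

\smallskip
\noindent(Q3) Take $B=\C[c_1,\dots,c_l,\hbar]$ and $h=\hbar$. There is a deformation $\D$ of $Y$ of infinite order such that $\kappa(\D)\equiv\sum_i[L_i]\otimes c_i$ modulo $\hbar$. It has an anti-automorphism $\sigma$ which fixes each $c_i$, sends $\hbar$ to $-\hbar$, and is the identity modulo $\hbar$. The algebras of the introduction are
$$\C[\X]=\Gamma(Y,\D)/(\hbar),\qquad \A=\Gamma(Y,\D)/(\hbar-1).$$
The sheaf $\D$ is the completion along $Y$ of the canonical quantisation \cite{BK1} of the universal Poisson deformation. See \cite[\S2.3]{Lo1} and \cite[\S3]{Lo2}.

\smallskip
The sign of $\kappa$ is a matter of convention. Changing it replaces every $c_i$ by $-c_i$, which has no effect on our theorems.

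\begin{lem}\label{positive}
The variety $X^{\rm reg}$ has no non-zero homogeneous $j$-form of degree $\leq0$ for $j\geq1$. In particular $Y$ is positive.
\end{lem}

\begin{proof}
The singularities of $X$ are canonical \cite{Bea}. By \cite{Keb}, reflexive differential forms can be pulled back along any morphism of klt varieties. This pull-back is functorial, and agrees with the usual one wherever smooth points map to smooth points. Apply it to the action map $a:\mathbb{A}^1\times X^{\rm reg}\ra X$ and a $j$-form $\beta$ of degree $w$. The restriction of the regular form $a^*\beta$ to $\{t\}\times X^{\rm reg}$ equals $t^w\beta$ for $t\neq0$. For $t=0$ it is zero, because the map then factors through a point. So $\beta=0$ or $w>0$. The last assertion now follows from (Q1).
\end{proof}

\subsection{Line Bundles}
For $\chi\in\N^l$ put $L_\chi=\bigotimes_iL_i^{\chi_i}$, and let
$$\bar R=\bigoplus_{\chi\in\N^l}\Gamma(\tX,L_\chi).$$
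This is a finitely generated domain, since the $L_i$ are globally generated. We call $\chi$ the \emph{weight}, and keep the word \emph{degree} for the $\Gm$-grading. From now on homogeneous means homogeneous for both. After twisting the equivariant structures on the $L_i$ we may assume that $\bar R$ is generated in positive degrees.

The bimodules in the next proof are the translation bimodules of \cite[\S5.1]{BPW}. We give the construction because we need their multiplication and its compatibility with $\sigma$.

\begin{prop}\label{algebra}
There is an algebra $\R=\bigoplus_{\chi\in\N^l}\R_\chi$, graded by weight and degree, with the following properties:
\begin{enumerate}
\item $\R_0=\Gamma(Y,\D)$, the element $\hbar$ is central, and $[c_i,s]=\chi_i\hbar s$ for $s\in\R_\chi$;
\smallskip
\item $\R$ is free over $B$, and $\R/\m\R=\bar R$;
\smallskip
\item $R:=\R/\hbar\R$ is commutative;
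\smallskip
\item $\sigma$ extends to an anti-involution of $\R$ which is the identity on $R$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{rigidity}(3) the bundle $L_\chi$ lifts to a locally free right $\D$-module $\LL_\chi$. Its endomorphism sheaf $\D'$ is obtained by regluing $\D$, using conjugation by the transition functions $g$ of $\LL_\chi$. So it is a deformation, and $\D'/\hbar\D'=\D/\hbar\D$. Conjugation by $g$ is $1+\hbar g^{-1}H_g$ modulo $\m^2$. Therefore
$$\kappa(\D')=\kappa(\D)\pm[L_\chi]\otimes\hbar,$$
where the sign does not depend on $\chi$. By (Q3) this is also the class of the deformation obtained from $\D$ by the substitution $c_i\mapsto c_i\pm\chi_i\hbar$. By Lemma~\ref{rigidity} the two are uniquely isomorphic. The isomorphism is the identity modulo $\hbar$, by part (1) of that lemma applied over $B/(\hbar)$.

After changing the sign of the $c_i$ if necessary, $\LL_\chi$ is thus a $\D$-bimodule in which
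\begin{equation}\label{shift}
\hbar s=s\hbar,\qquad c_is-sc_i=\chi_i\hbar s.
\end{equation}
The two actions agree modulo $\hbar$. By parts (1) and (3) of Lemma~\ref{rigidity}, a bimodule which lifts $L_\chi$, is locally free on the right and satisfies (\ref{shift}) is unique up to unique isomorphism. The same is true over $B/(\hbar)$.

This uniqueness gives isomorphisms $\LL_\chi\otimes_\D\LL_{\chi'}\ra\LL_{\chi+\chi'}$, and shows that they are associative, and commutative modulo $\hbar$. Exchanging the two actions on $\LL_\chi$ by means of $\sigma$ preserves (\ref{shift}). So, again by uniqueness, $\sigma$ extends to an anti-involution of $\bigoplus_\chi\LL_\chi$ which is trivial modulo $\hbar$.

Put $\R_\chi=\Gamma(Y,\LL_\chi)$. Since $H^1(Y,L_\chi)=0$, the module $\Gamma(Y,\LL_\chi/\LL_\chi\m^j)$ is free over $B/\m^j$ and reduces to $\Gamma(Y,L_\chi)$. The degrees are bounded below, so in each degree the inverse system stabilises. This proves (2), and the other parts have been shown above.
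\end{proof}

Let $f\in\bar R$ be homogeneous, with all coordinates of its weight positive. The open set $\tX_f$ on which $f$ does not vanish is affine, and
\begin{equation}\label{chart}
\bar R[f^{-1}]=\bigoplus_{\chi\in\Z^l}\Gamma(\tX_f,L_\chi).
\end{equation}
Finitely many such sets cover $Y$. So the torsor $P\ra Y$ under $T=\Gm^l$ defined by the $L_i$ is an open subset of $\Spec\bar R$.

\subsection{Reduction Modulo $p$}
Fix a homogeneous presentation of $R$ with the $c_i$ among the generators. Choose an integer $N\geq2$ such that the generators have degree at most $Ne/2$ and the relations have degree at most $Ne$.

\begin{lem}\label{model}
The objects above, and the chosen presentation, are defined over a finitely generated subring $S\subseteq\C$ which is smooth over $\Z$ and contains $1/(e\,N!)$. It can be chosen so that Proposition~\ref{algebra} holds over $S$ and, for every homomorphism $S\ra\K$:
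\begin{enumerate}
\item $R_\K$ is a domain, and $X_\K$ is normal and Cohen--Macaulay with symplectic smooth locus;
\smallskip
\item $Y_\K$ is smooth, symplectic and positive, and $P_\K$ is open in $\Spec\bar R_\K$;
\smallskip
\item $\Gamma(Y_\K,L_\chi)=(\bar R_\K)_\chi$ for all $\chi\in\N^l$.
\end{enumerate}
\end{lem}

\begin{proof}
By generic freeness there is a model $\bar R_S$ which is free over $S$. Lift its generators to homogeneous elements $x_j\in\R$. The defining relations of $\bar R_S$, evaluated at the $x_j$, lie in $\m\R$. The elements $[x_i,x_j]$ and $\sigma(x_j)-x_j$ lie in $\hbar\R$. Enlarge $S$ by the finitely many coefficients needed to express these facts, and let $\R_S$ be the $S$-algebra generated by $\hbar$, the $c_i$ and the $x_j$. Then $\R_S/\m\R_S=\bar R_S$. Lifts of a homogeneous basis of $\bar R_S$ span $\R_S$ over $S[c_1,\dots,c_l,\hbar]$ by induction on degree, and they are independent because they are so in $\R$. Thus Proposition~\ref{algebra} holds over $S$.

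Over $\C$ the ring $R$ is a domain, since it is graded and its associated graded ring for the ideal $(c_1,\dots,c_l)$ is the polynomial ring $\bar R[c_1,\dots,c_l]$. The remaining conditions are obtained by inverting one element of $S$; see \cite[\S9]{EGA}. Geometric integrality, normality, smoothness, the Cohen--Macaulay property and codimension pass from the generic fibre to nearby fibres. The formation of reflexive hulls commutes with base change over a dense open subset of $\Spec S$, so Lemma~\ref{positive} holds for $X_\K^{\rm reg}$.

Finally, the relative spectrum of $\bigoplus_{\chi\in\N^l}L_\chi$ over $\tX$ is proper over $\Spec\bar R$. So the cohomology of its structure sheaf is finitely generated, and by generic freeness we may assume that it commutes with base change. This computes $H^i(\tX_\K,L_\chi)$ for all $\chi$ at once. As $\tX_\K$ is Cohen--Macaulay and $\tX_\K\setminus Y_\K$ has codimension at least $4$, we obtain (3) and $H^1(Y_\K,\OO)=0$.
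\end{proof}

\emph{From now on we fix $S\ra\K$ and drop the subscript $\K$.} Note that $p>N\geq2$ and that $p$ does not divide $e$.

\section{Lifting $p$th Powers to the Centre}\label{lifting}

The variety $\Spec R$ is Poisson, and is flat over $\PP$ with zero fibre $\Spec\bar R$. So it is smooth over $\PP$ along $P$. Near a point of $P$ it has coordinates $c_i,s_i,y_j$, where the $y_j$ have weight zero and lift coordinates on $Y$, and $s_i$ lifts a local generator of $L_i$. We have
$$\{c_i,c_j\}=\{c_i,y_j\}=0,\qquad\{c_i,s_j\}=\delta_{ij}s_j,$$
and the matrix $(\{y_i,y_j\})$ is invertible at the point. Thus the bracket is non-degenerate along $P$. We can therefore choose a smooth symplectic open subset $M\subseteq\Spec R$, stable under $\Gm\times T$, which is smooth over $\PP$ and has zero fibre $P$.

By a \emph{chart} we mean a subset $U=\Spec R[f^{-1}]$ of $M$ with $f$ homogeneous. If $\hat f\in\R$ is a homogeneous lift of $f$, then $\ad\hat f$ is nilpotent on $\R/\hbar^j\R$, so the powers of $\hat f$ form an Ore set there. Put
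\begin{equation}\label{micro}
\E(U)=\varprojlim_j\,(\R/\hbar^j\R)[\hat f^{-1}].
\end{equation}
This is the usual microlocalisation. It defines a sheaf $\E$ on $M$ which has no $\hbar$-torsion, is $\hbar$-adically complete in each homogeneous component, and satisfies $\E/\hbar\E=\OO_M$.

\begin{lem}\label{nobivector}
Let $\Pi$ be a bivector field on $M$ of weight zero and degree at most $-2e$, such that $\Pi(c_i,\cdot)=0$ for all $i$. Then $\Pi=0$.
\end{lem}

\begin{proof}
The hypothesis says that $\Pi$ is a section of $\Lambda^2T_{M/\PP}$. If it is not zero then it vanishes to finite order along $P$, because $M$ is irreducible. The coefficient of some monomial in the $c_i$ in its leading term is a non-zero $T$-invariant bivector field on $P$, of degree at most $-2e$.

The sheaf on $Y$ of such invariant fields has a filtration with quotients $\Lambda^jT_Y\otimes\Lambda^{2-j}\mathrm{Lie}(T)$ for $j=0,1,2$. The isomorphism $\Lambda^jT_Y\cong\Omega^j_Y$ raises degrees by $je$. So for some $j$ there is a non-zero $j$-form on $Y$ of degree at most $(j-2)e$. This contradicts the positivity of $Y$.
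\end{proof}

Let $\mathsf{C}$ be the Cartier operator on closed $1$-forms \cite{Car}. It is additive, and it satisfies $\mathsf{C}(a^p\beta)=a\,\mathsf{C}\beta$ and $\mathsf{C}(a^{p-1}da)=da$. On a smooth affine variety its kernel consists of the exact forms. For every vector field $\eta$ we have
\begin{equation}\label{cartier}
\big((\mathsf{C}\beta)(\eta)\big)^p=\beta(\eta^p)-\eta^{p-1}\big(\beta(\eta)\big).
\end{equation}

Let $U$ be a chart, let $g\in\OO(U)$ be homogeneous and let $m\geq p+1$. An \emph{$m$-lift} of $g^p$ is a homogeneous element
\begin{equation}\label{shape}
z=\hat g^p-\hbar^{p-1}\hat v\in\E(U),
\end{equation}
where $\hat g$ is a homogeneous lift of $g$, such that $[z,\E(U)]\subseteq\hbar^m\E(U)$. Write $v$ for the image of $\hat v$ in $\OO(U)$. Since $\ad(\hat g^p)=(\ad\hat g)^p$, the element (\ref{shape}) is a $(p+1)$-lift if and only if $H_g^p=H_v$. The following observation is from \cite{BK2}.

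\begin{lem}\label{first}
Every $g^p$ has a $(p+1)$-lift.
\end{lem}

\begin{proof}
The symplectic form $\omega$ on $M$ has degree $e$, which is invertible in $\K$. So $\omega=d\gamma$ by Cartan's formula. Put $\eta=H_g$. The Lie derivative $\mathsf{L}_\eta\gamma=\iota_\eta\omega+d(\gamma(\eta))$ is exact, say equal to $da$. Then $\mathsf{L}_{\eta^p}\gamma=\mathsf{L}_\eta^p\gamma=d(\eta^{p-1}a)$, and so $\iota_{\eta^p}\omega$ is exact. Hence $\eta^p=H_v$ for some $v$, which we may take to be homogeneous.
\end{proof}

A $\K[\hbar]$-linear derivation $\theta$ of $\E(U)$ induces a vector field $\bar\theta$ on $U$ which preserves the bracket. We write $\beta_\theta$ for the closed form $\beta_{\bar\theta}$. The next calculation will be used twice.

\begin{lem}\label{key}
If $z$ is a $(p+1)$-lift of $g^p$ then
$$\theta(z)\equiv-\hbar^{p-1}\big((\mathsf{C}\beta_\theta)(H_g)\big)^p\pmod{\hbar^p}.$$
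\end{lem}

\begin{proof}
In characteristic $p$ we have
$$\theta(\hat g^p)=\sum_{i=0}^{p-1}\hat g^i\,\theta(\hat g)\,\hat g^{p-1-i}=(\ad\hat g)^{p-1}\theta(\hat g).$$
So $\theta(z)$ is divisible by $\hbar^{p-1}$, and the quotient reduces to
$$H_g^{p-1}(\bar\theta g)-\bar\theta v=H_g^{p-1}\big(\beta_\theta(H_g)\big)-\beta_\theta(H_g^p).$$
Now apply (\ref{cartier}).
\end{proof}

\begin{prop}\label{central}
For every chart $U$ and every homogeneous $g\in\OO(U)$ there is a central element of $\E(U)$ of the form (\ref{shape}).
\end{prop}

\begin{proof}
Suppose that $m\geq p+1$ and that $m$-lifts exist for all $U$ and $g$. We shall show that every $m$-lift can be changed into an $(m+1)$-lift by adding a multiple of $\hbar^{m-1}$. The proposition then follows from Lemma~\ref{first} and completeness.

If $z\in\E(U)$ is any homogeneous element which is central modulo $\hbar^m$, then $\theta_z=\hbar^{-m}\ad z$ is a derivation. Write $\beta_z$ for its closed form. We claim that $\mathsf{C}\beta_z$ depends only on $z$ modulo $\hbar$. Suppose that $z=\hbar^iz'$ with $1\leq i\leq m-2$. Then $z'$ is central modulo $\hbar^2$, so its image in $\OO(U)$ is Poisson central and is therefore a $p$th power. Let $z''$ be an $m$-lift of it. Subtracting $\hbar^iz''$ from $z$ does not change $\beta_z$, and makes $z$ divisible by $\hbar^{i+1}$. So if $z\in\hbar\E(U)$ we may assume that $z\in\hbar^{m-1}\E(U)$. In that case $\bar\theta_z$ is Hamiltonian and $\mathsf{C}\beta_z=0$. This proves the claim.

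We may now define $\nu(g)=\mathsf{C}\beta_z$, where $z$ is any homogeneous element which reduces to $g^p$ and is central modulo $\hbar^m$. Extend $\nu$ additively to $\OO(U)$. If $z,z'$ reduce to $g^p,g'^p$ then $\beta_{zz'}=g^p\beta_{z'}+g'^p\beta_z$. It follows that $\nu:\OO(U)\ra\Omega^1(U)$ is a $\K$-linear derivation. Hence
$$\Pi(g,g')=\nu(g)(H_{g'})$$
is a derivation in each argument. It involves no choices, so it is defined on all of $M$.

Let $z,z'$ be $m$-lifts of $g^p,g'^p$. Lemma~\ref{key} gives
$$[z,z']=\hbar^m\theta_z(z')\equiv-\hbar^{m+p-1}\,\Pi(g,g')^p\pmod{\hbar^{m+p}}.$$
The left hand side is skew-symmetric, so $\Pi$ is a bivector field. The same formula shows that $\Pi$, if non-zero, has weight zero and degree $-(m+p-1)e/p\leq-2e$. Next, $\ad c_i$ acts in weight $\chi$ as $\chi_i\hbar$, and $\chi_i^p=\chi_i$ in $\K$. Therefore
\begin{equation}\label{ui}
u_i:=c_i^p-\hbar^{p-1}c_i
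\end{equation}
is central, and $\nu(c_i)=0$. By Lemma~\ref{nobivector} we have $\Pi=0$.

The Hamiltonian vector fields span the tangent sheaf, so $\nu=0$. Thus for every $m$-lift $z$ the form $\beta_z$ is exact, and $\bar\theta_z=H_a$ for a homogeneous $a\in\OO(U)$. If $\hat a$ is a homogeneous lift of $a$ then $z-\hbar^{m-1}\hat a$ is an $(m+1)$-lift.
\end{proof}

\section{Trivialising the Centre}\label{trivial}

Let $\ZZ\subseteq\E$ be the subsheaf spanned by the homogeneous central sections whose degree is divisible by $p$. It contains $t:=\hbar^p$ and the elements $u_i$ of (\ref{ui}). Its weights lie in $p\Z^l$, because its sections commute with the $c_i$.

\begin{lem}\label{quotient}
We have $\ZZ\cap\hbar\E=t\ZZ$ and $\ZZ/t\ZZ=\OO_M^p$. Every homogeneous section of $\ZZ$ over a chart has the form (\ref{shape}).
\end{lem}

\begin{proof}
Write a non-zero homogeneous section as $z=\hbar^iz'$ with $z'\notin\hbar\E$. Then $z'$ is central, so it reduces to a $p$th power and its degree is divisible by $p$. Hence $p$ divides $ie$, and so divides $i$. This gives the first equality. The rest follows from Proposition~\ref{central}.
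\end{proof}

We give $\ZZ$ a Poisson bracket by the well known method of dividing commutators by $p$, used for the Weyl algebra in \cite{BKo}.

\begin{lem}\label{bracket}
The sheaf $\ZZ$ has a $\K[t]$-bilinear Poisson bracket of weight zero and degree $-pe$ such that:
\begin{enumerate}
\item the induced bracket on $\OO_M^p$ is $\{g^p,g'^p\}=\{g,g'\}^p$;
\smallskip
\item the $u_i$ Poisson commute with all sections of weight zero;
\smallskip
\item $\sigma$ acts by a Poisson automorphism which fixes the $u_i$ and sends $t$ to $-t$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $S$ is smooth over $\Z$, the map $S\ra\K$ lifts to the ring $W$ of Witt vectors of length three over $\K$. Applying (\ref{micro}) to $\R_S\otimes_SW$ gives a sheaf $\tilde\E$ which reduces to $\E$ modulo $p$ and carries the anti-involution $\sigma$. Both $\tilde\E$ and its quotients by powers of $\hbar$ are flat over $W$.

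Let $z\in\ZZ(U)$ have a lift $\tilde z\in\tilde\E(U)$. Then $\ad\tilde z$ is divisible by $p$, and $p^{-1}\ad\tilde z$ induces a $\K[\hbar]$-linear derivation $\delta_z$ of $\E(U)$. Another choice of lift changes $\delta_z$ by an inner derivation. So for central $z'$ the element $\delta_z(z')$ is well defined, and it is central. This pairing is skew-symmetric and is a derivation in each argument. It satisfies the Jacobi identity, as one sees on dividing the Jacobi identity in $\tilde\E$ by $p^2$.

Write a homogeneous $z$ as in (\ref{shape}), and choose $\tilde z=\tilde g^p-\hbar^{p-1}\tilde v$. Then $\ad\tilde z\equiv p\hbar g^{p-1}H_g$ modulo $\hbar^2$. So $\delta_z=\hbar\theta$ for a derivation $\theta$ with $\beta_\theta=-g^{p-1}dg$, and $\mathsf{C}\beta_\theta=-dg$. If $z'\in\ZZ(U)$ is homogeneous and reduces to $g'^p$, then Lemma~\ref{key} gives
$$\delta_z(z')\equiv-t\{g,g'\}^p\pmod{\hbar^{p+1}}.$$
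Hence $\{z,z'\}:=-t^{-1}\delta_z(z')$ is a Poisson bracket on $\ZZ$ which satisfies (1). Part (2) holds because $c_i$ commutes with the sections of $\tilde\E$ of weight zero. For (3), note that $\sigma$ changes the sign both of commutators and of $t$, and that it fixes $u_i$ because $p$ is odd.
\end{proof}

We can now construct the $p$-centre of $\R$.

\begin{prop}\label{pcentre}
There is a homogeneous $\K$-algebra homomorphism $\xi:R^p\ra Z(\R)$ such that $\xi(g^p)$ reduces to $g^p$ modulo $\hbar$ for all $g\in R$, and $\xi(c_i^p)=u_i$ for all $i$.
\end{prop}

\begin{proof}
Put $\ZZ'=\OO_M^p[t]$, with the bracket of Lemma~\ref{bracket}(1). Regard it as an algebra over $\K[u_1,\dots,u_l,t]$ by sending $u_i$ to $c_i^p$. We shall compare $\ZZ'$ with $\ZZ$.

The involution $\sigma$ acts trivially on $\ZZ/t\ZZ$ and by $-1$ on $t\ZZ/t^2\ZZ$. So its invariants in $\ZZ/t^2\ZZ$ form a Poisson subalgebra which contains the $u_i$ and maps isomorphically to $\OO_M^p$. This gives an isomorphism of Poisson algebras
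\begin{equation}\label{orderone}
\ZZ'/t^2\ZZ'\cong\ZZ/t^2\ZZ
\end{equation}
over $\K[u_1,\dots,u_l,t]$, which is the identity modulo $t$.

Let $\n=(u_1,\dots,u_l,t)$. By Lemma~\ref{quotient} and the flatness of $M$ over $\PP$, the sequence $t,u_1,\dots,u_l$ is regular on $\ZZ$. The quotient is the structure sheaf of the Frobenius twist of $P$. The same holds for $\ZZ'$. Divide all degrees and weights by $p$ for the moment. By Lemma~\ref{bracket}, the weight zero parts of $\ZZ/\n^{N+1}\ZZ$ and $\ZZ'/\n^{N+1}\ZZ'$ are then deformations of order $N$ of the Frobenius twist of $Y$, in the sense of Section~\ref{rigid} with $h=0$. They agree to order one by (\ref{orderone}). Since $e\,N!\neq0$ in $\K$, they are isomorphic by Lemma~\ref{rigidity}(2).

In both sheaves, the part whose weight is the $i$th unit vector is a line bundle lifting the twist of $L_i$. These two lifts are isomorphic by Lemma~\ref{rigidity}(3), and the remaining weight spaces are tensor products of their powers. We obtain a homogeneous isomorphism of algebras
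$$\phi:\ZZ'/\n^{N+1}\ZZ'\ra\ZZ/\n^{N+1}\ZZ$$
over $\K[u_1,\dots,u_l,t]$. It is the identity modulo $t$, by the uniqueness statements of Lemma~\ref{rigidity} applied over $\K[u_1,\dots,u_l]$. We return to the original gradings.

Put $q=p(N+1)$, so that $\n^{N+1}\subseteq\m^q$. The sheaf $\E/\m^q\E$ is filtered with quotients $\OO_P\otimes\m^j/\m^{j+1}$. By Lemma~\ref{model}(3) and induction along this filtration, the natural map
$$(\R/\m^q\R)_\chi\ra\Gamma(M,\E/\m^q\E)_\chi$$
is bijective for all $\chi\in\N^l$. So $\phi$ yields a homogeneous homomorphism
$$\bar\xi:R^p\ra\R/\m^q\R$$
with central image. It sends $c_i^p$ to $u_i$, and modulo $\hbar$ it is induced by the inclusion $R^p\subseteq R$.

The ideal $\m^q\R$ is zero in degrees less than $p(N+1)e$. Thus for each generator $g$ of our presentation of $R$, the element $\bar\xi(g^p)$ has a unique homogeneous lift $\xi(g^p)\in\R$. The relations of $R^p$ have degree at most $pNe$, so these lifts satisfy them and define a homomorphism $\xi$. The algebra $\R$ is generated by $\hbar$ and lifts of the generators of $R$. The commutator of $\xi(g^p)$ with such a lift has degree at most $(p+1)Ne/2$ and lies in $\m^q\R$, so it is zero. Hence $\xi$ has central image. The two required identities hold for generators for the same degree reason, and therefore hold in general.
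\end{proof}

\section{Proof of the Main Theorems}\label{Proofs}

\subsection{Poisson Centres}
Recall that $\K[\X]=R_0$ is free over $\K[c_1,\dots,c_l]$, with zero fibre $A=\K[X]$.

\begin{lem}\label{poisson}
The Poisson centre of $A$ is $A^p$. The Poisson centre of $\K[\X]$ is free over $\K[\X]^p$, with basis the monomials $c_1^{a_1}\cdots c_l^{a_l}$ where $0\leq a_i<p$.
\end{lem}

\begin{proof}
A Poisson central element of $A$ has zero differential on the smooth locus. It is thus a $p$th power in the field of fractions, and so in $A$ by normality.

Choose homogeneous elements $g_j\in\K[\X]$ lifting a basis of $A$, and let $\mathfrak c=(c_1,\dots,c_l)$. The associated graded algebra of $\K[\X]$ for the $\mathfrak c$-adic filtration is $A[c_1,\dots,c_l]$. The leading term of a Poisson central element has Poisson central coefficients, which therefore lie in $A^p$. The filtration is finite in each degree. It follows that the elements $g_j^pc^a$ with $a\in\N^l$ form a basis of the Poisson centre. Those with $a\in p\N^l$ form a basis of $\K[\X]^p$, and the lemma follows.
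\end{proof}

\subsection{The Centre of the Quantisation}
We deduce Theorem~\ref{main1} by the usual comparison of associated graded algebras, as in \cite{Vel} or the proof of \cite[Theorem~3]{Top}.

\begin{proof}[Proof of Theorem~\ref{main1}]
Restrict the map of Proposition~\ref{pcentre} to weight zero and set $\hbar=1$. This gives part (1).

Consider the map $\bigoplus_aZ_p\,c^a\ra Z(\A)$, where the sum runs over $0\leq a_i<p$. The algebra $\gr Z(\A)$ is contained in the Poisson centre of $\K[\X]$. By Lemma~\ref{poisson} the associated graded of our map is a bijection onto that Poisson centre. So the map itself is bijective. The same monomials $c^a$ form a basis of $\K[c_1,\dots,c_l]$ over $\K[c_1^p-c_1,\dots,c_l^p-c_l]$, which proves part (2).

In $\A_\lambda$ the element $\xi(c_i^p)$ becomes $\lambda_i^p-\lambda_i$, so the map in part (3) is defined. The associated graded algebra of its source is a quotient of $\K[\X]^p/(c_1^p,\dots,c_l^p)\cong A^p$. On the other hand $\gr\A_\lambda=A$, so $\gr Z(\A_\lambda)\subseteq A^p$ by Lemma~\ref{poisson}. The composite $A^p\ra\gr Z(\A_\lambda)\subseteq A^p$ is the identity. Hence the map is an isomorphism on associated graded algebras, and so is an isomorphism.
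\end{proof}

\subsection{Frobenius-Constant Quantisations}
Let $f\in R$ be homogeneous, with all coordinates of its weight positive, and let $\bar f$ be its image in $\bar R$. Formula (\ref{micro}) defines an algebra $\E_f$, whether or not $\Spec R[f^{-1}]$ lies in $M$. Put
$$\D_\lambda(\tX_{\bar f})=(\E_f)_0/(c_i-\lambda_i\hbar:1\leq i\leq l),$$
where the subscript denotes weight zero. By (\ref{chart}) this is a flat complete deformation of $\OO(\tX_{\bar f})$ over $\K[\hbar]$. These algebras glue to the sheaf $\D_{\K,\lambda}$ of the introduction. Over $\C$ the same formula recovers, on $Y$, the specialisation of $\D$ at $c_i=\lambda_i\hbar$.

\begin{proof}[Proof of Theorem~\ref{main2}]
The element $\xi(f^p)$ is invertible in $\E_f$, because it is invertible modulo $\hbar$. So $\xi$ extends to a central homomorphism $R[f^{-1}]^p\ra\E_f$, and these extensions are compatible with restriction. In $\D_\lambda$ the element $\xi(c_i^p)=u_i$ becomes $(\lambda_i^p-\lambda_i)\hbar^p$, which is zero when $\lambda\in\Fp^l$. In weight zero we therefore obtain a central homomorphism
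$$\OO(\tX_{\bar f})^p\ra\D_\lambda(\tX_{\bar f})$$
which reduces to the inclusion modulo $\hbar$.
\end{proof}

\subsection{Simple Modules and the Azumaya Locus}
Once the centre is known, Theorem~\ref{main3} follows by a codimension two argument of the kind used in \cite{BG, Tik}.

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $Q=\R_0/(c_i-\lambda_i\hbar:1\leq i\leq l)$, and let $C\subseteq Q$ be generated by $\hbar$ and the image of $\xi$. Setting $\hbar=0$ in $C\subseteq Q$ gives $A^p\subseteq A$, and setting $\hbar=1$ gives $Z(\A_\lambda)\subseteq\A_\lambda$. Thus $Q$ is a domain and a finite graded $C$-module. It is a maximal Cohen--Macaulay $C$-module, because $A$ is Cohen--Macaulay.

Let $E\subseteq\End_C(Q)$ be the subalgebra generated by the left multiplications and the operators $\hbar^{-1}\ad a$ with $a\in Q$. Put $G=\End_C(Q)/E$, a finite graded $C$-module. Let $x$ be a smooth point of $\Spec A^p\subseteq\Spec C$. Then $C$ is regular at $x$, so $Q$ is free there, of rank $p^{2n}$. On the smooth locus of $X$ the Hamiltonian vector fields span the tangent sheaf, and functions and vector fields generate all $\OO^p$-linear endomorphisms of $\OO$. By Nakayama's lemma $G$ vanishes at $x$.

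Since $X$ is normal, the support of $G$ meets $\{\hbar=0\}$ in dimension at most $2n-2$. The support is a cone, so its dimension is at most $2n-1$. The action map
$$\Gm\times\Spec Z(\A_\lambda)\ra\Spec C[\hbar^{-1}]$$
is an \'etale cover of degree $e$. It follows that $\A_\lambda$ is a maximal Cohen--Macaulay module of rank $p^{2n}$ over $Z:=Z(\A_\lambda)$, and that
$$\A_\lambda\otimes_Z\A_\lambda^{\rm op}\ra\End_Z(\A_\lambda)$$
is surjective outside a closed subset of codimension at least $2$. Over the smooth locus of $\Spec Z$ this is a map between vector bundles of the same rank. Its determinant vanishes on a divisor or nowhere, so it vanishes nowhere. This proves (2).

The domain $\A_\lambda$ has rank $p^{2n}$ over its centre, so it satisfies the identities of $p^n\times p^n$ matrices and its simple modules have dimension at most $p^n$. By (2) this value is attained, which proves (1).
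\end{proof}

\begin{rem}
{\rm The Azumaya locus can be larger than the smooth locus. For the nilpotent cone of a semisimple Lie algebra and $\lambda=0$, which corresponds to the Steinberg block, the algebra $\A_{\K,\lambda}$ is Azumaya over the whole of the cone; see \cite[\S5.2]{BMR}.}
\end{rem}

\end{document}
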